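\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

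\title[Schr\"odinger operators with unpredictable potentials]{Lyapunov exponents and spectral types of Schr\"odinger operators with unpredictable potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider one-dimensional Schr\"odinger operators with dependent random potentials. We first make Kotani's theorem quantitative and remove its stationarity assumption. For ergodic potentials, the geometric mean of the Lyapunov exponent is bounded below by the prediction error of the potential, in analogy with the Szeg\H o--Kolmogorov formula. For arbitrary bounded potentials, prediction errors that stay positive on average imply pure point spectrum for almost every boundary condition, and this persists under decay $n^{-\alpha}$ with $\alpha<1/2$. We then turn to the critical decay $n^{-1/2}$ and show that, for a wide class of stationary processes, the transition between singular continuous and pure point spectrum is determined by the spectral density. No independence, Markov property, or summability of correlations is assumed.
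\end{abstract}

\maketitle

{\scriptsize\tableofcontents}

\section{Introduction}

Localization in one dimension is usually proved for potentials that are independent, Markov, or rapidly mixing. Kotani theory indicates that a much weaker property is responsible for it. If an ergodic potential is \emph{nondeterministic}, meaning that it is not a measurable function of its past, then its Lyapunov exponent is positive almost everywhere \cite{K,S83}; see \cite{D} for a survey. By spectral averaging \cite{SW}, the half-line operator then has pure point spectrum for almost every boundary condition. This theory has two limitations. It gives no lower bound on the Lyapunov exponent in terms of how unpredictable the potential is. It also relies on stationarity, which is lost as soon as one adds a general background potential or multiplies by a decaying envelope. The aim of this paper is to remove both limitations.

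The extension of one-dimensional localization to nonstationary potentials is singled out as a problem by Goldsheid \cite{G}, who also asks what survives when a stationary product of matrices is perturbed by a deterministic sequence. He proved exponential growth of nonstationary Markov-dependent products under a norm gap condition. For independent potentials, localization was established by Gorodetski--Kleptsyn \cite{GK}. Localization is also known for several structured dependent models, including correlated Kunz--Souillard models \cite{DG}, block factors of independent variables \cite{DGK}, and, by recent work of Pastur--Shamis \cite{PS}, functions of stationary Markov chains with a norm gap. Without structural assumptions, Remling's oracle theorem \cite{R} shows that absolutely continuous spectrum forces asymptotic predictability. However, it does not distinguish between singular spectral types, and its conclusion is automatic for decaying potentials.

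We work in the following setting, which covers every uniformly bounded random potential.

\begin{hypothesis}\label{hyp}
Let $(\cF_n)_{n\ge0}$ be a filtration on a probability space $\Omega$, and denote $\bbE_n=\bbE[\,\cdot\,|\cF_n]$. For $n\ge1$, let $V_n$ be real-valued and $\cF_n$-measurable, with $|V_n|\le A$ for a constant $A>0$. Define the innovations and the prediction errors by
\[
\xi_n:=V_n-\bbE_{n-1}V_n,\qquad \sigma_n^2:=\bbE_{n-1}\xi_n^2 .
\]
\end{hypothesis}

For $\beta\in\bbR$, let $H^\beta$ be the operator on $\ell^2(\bbN)$ given by the left-hand side of
\begin{equation}\label{eig}
u(n+1)+u(n-1)+V_nu(n)=Eu(n),\qquad n\ge1,
\end{equation}
with the boundary condition $u(0)=\beta u(1)$. We denote by $\mu^\beta$ the spectral measure of its cyclic vector $\delta_1$. The transfer matrices are
\[
T_{M,N}(E):=\begin{pmatrix}E-V_N&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}E-V_{M+1}&-1\\1&0\end{pmatrix},\qquad T_N:=T_{0,N}.
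\]
For an ergodic potential, the Lyapunov exponent is $L(E)=\lim_N N^{-1}\bbE\log\|T_N(E)\|$.

By the Szeg\H o--Kolmogorov formula, the linear prediction error of a stationary sequence is the geometric mean of its spectral density. Our first result is a nonlinear counterpart, in which the Lyapunov exponent takes the place of the spectral density.

\begin{theorem}\label{thm.szego}
Let $(V_n)_{n\in\bbZ}$ be stationary and ergodic with $|V_n|\le A$, and let
\[
\sigma^2:=\bbE\big(V_1-\bbE[V_1\,|\,V_0,V_{-1},\dots]\big)^2 .
\]
Then, for every $R\ge2+A$,
\begin{equation}\label{szego}
\exp\left(\frac1\pi\int_{-R}^R\frac{\log L(E)}{\sqrt{R^2-E^2}}\,dE\right)\ge\frac{4\sigma^2}{R^4}.
\end{equation}
\end{theorem}

The potential is nondeterministic precisely when $\sigma^2>0$. Thus Kotani's conclusion that $L>0$ almost everywhere improves to integrability of $\log L$. In particular,
\[
|\{E\in[-R,R]:L(E)<\varepsilon\}|=O\big(1/|\log\varepsilon|\big),\qquad \varepsilon\downarrow0,
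\]
with a constant that depends only on $R$ and $\sigma$. For comparison, consider a potential $\lambda X_n$, where $X$ has spectral density $S$. Under suitable mixing assumptions, $L(2\cos k)\sim\lambda^2S(2k)/(8\sin^2k)$ as $\lambda\to0$, away from exceptional energies \cite{PF,CS,BS,SS}. For independent $X_n$, formal substitution of this formula gives $\sigma^2/2$ on the left of \eqref{szego}, against $\sigma^2/4$ on the right.

In the continuum one obtains the analog of Krein's condition from prediction theory.

\begin{theorem}\label{thm.krein}
Let $(V(x))_{x\in\bbR}$ be a measurable, stationary, ergodic, nondeterministic process with $0\le V\le A$. Then the Lyapunov exponent of $-\frac{d^2}{dx^2}+V$ satisfies
\[
\int_0^\infty\frac{|\log L(k^2)|}{1+k^2}\,dk<\infty .
\]
\end{theorem}

For instance, a bounded ergodic potential with $L(E)=O(e^{-c\sqrt E})$ as $E\to\infty$, for some $c>0$, must be deterministic.

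Our main result makes no stationarity assumption.

\begin{theorem}\label{thm.pp}
Assume Hypothesis \ref{hyp} and let $0\le\alpha<1/2$. Suppose that $|V_n|\le An^{-\alpha}$ and that, almost surely,
\begin{equation}\label{unpred}
\liminf_{N\to\infty}\frac1{N^{1-2\alpha}}\sum_{n=1}^N\sigma_n^2>0 .
\end{equation}
Then the following statements hold almost surely.

(a) For almost every $E\in\bbR$, equation \eqref{eig} has a nonzero solution such that
\begin{equation}\label{decay}
u(n)=O\big(\exp(-n^{1-2\alpha-\varepsilon})\big)\qquad\text{for every }\varepsilon>0 .
\end{equation}

(b) For almost every $\beta$, the operator $H^\beta$ has pure point spectrum, and all its eigenfunctions obey \eqref{decay}.
\end{theorem}

The exponent $1-2\alpha$ is optimal already for independent potentials \cite{KLS}. The theorem applies to the two perturbations of Kotani's setting mentioned above:

\begin{corollary}\label{cor}
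Let $(X_n)_{n\in\bbZ}$ be bounded, stationary, ergodic, and nondeterministic, let $(U_n)$ be an arbitrary bounded real sequence, and let $0\le\alpha<1/2$. Then the conclusions of Theorem \ref{thm.pp} hold for $V_n=n^{-\alpha}(U_n+X_n)$.
\end{corollary}

\begin{remark}\label{rem.bc}
Pure point spectrum cannot hold for all $\beta$ when the spectrum contains an interval \cite{dRMS}. If the conditional law of $V_1$ given $(V_n)_{n\ge2}$ is absolutely continuous, then our statements about almost every $\beta$ hold almost surely for each fixed $\beta$. This is Fubini's theorem, since $V_1$ and $\beta$ enter $H^\beta$ only through $V_1+\beta$. For their respective models, \cite{GK,PS} obtain exponential and dynamical localization without averaging over a parameter. We do not claim these stronger conclusions under \eqref{unpred}.
\end{remark}

It remains to discuss the critical exponent $\alpha=1/2$. Decaying random potentials were studied by Simon \cite{S82}, Delyon--Simon--Souillard \cite{DSS}, and Kiselev--Last--Simon \cite{KLS} for independent variables, and by Kotani--Ushiroya \cite{KU} for functions of a diffusion. For $V_n=n^{-1/2}X_n$ with i.i.d.\ centered $X_n$ of variance $\lambda^2$, the spectrum in $(-2,2)$ changes from singular continuous to pure point where $4-E^2=\lambda^2$ \cite{KLS}. We show that this transition depends on the process only through its spectral density.

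For a stationary process $X$, let $\cF_n$ be generated by $(X_j)_{j\le n}$ and set $r_n:=\|\bbE_0X_n\|_{L^2}$. The process is called \emph{regular} if $r_n\to0$. A regular process is centered and has a spectral density $S$, which we normalize by $\bbE X_0X_n=\frac1{2\pi}\int_0^{2\pi}e^{\ii n\theta}S(\theta)\,d\theta$.

\begin{theorem}\label{thm.crit}
Let $X\not\equiv0$ be bounded, stationary, ergodic, and regular, and let $V_n=n^{-1/2}X_n$. For $E=2\cos k$, $k\in(0,\pi)$, put
\[
\gamma(E):=\frac{S(2k)}{8\sin^2k}=\frac{S(2k)}{2(4-E^2)} .
\]
Then $\log\|T_N(E)\|/\log N\to\gamma(E)$ in measure on $\Omega\times(-2,2)$. Moreover, almost surely, for almost every $\beta$:

(a) The restriction of $\mu^\beta$ to $\{\gamma<1/2\}$ is singular continuous.

(b) The restriction of $\mu^\beta$ to $\{\gamma>1/2\}$ is pure point, provided that
\begin{equation}\label{loglog}
\sum_{n\ge2}\frac{r_n^2}{n\log n}<\infty .
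\end{equation}
\end{theorem}

Condition \eqref{loglog} holds as soon as $r_n=O(1/\log\log n)$. We do not know whether it can be omitted, and we make no claim about the set $\{\gamma=1/2\}$.

\begin{example}
Let $\epsilon_n$ be i.i.d., centered, and square integrable, and let $X_n=h\big(\sum_{j\ge0}c_j\epsilon_{n-j}\big)$, where $h$ is bounded and Lipschitz and $\bbE X_0=0$. Truncating the series at $j=n$ shows that $r_n^2\le C\sum_{j\ge n}c_j^2$. Hence \eqref{loglog} holds whenever $\sum_jc_j^2\log\log(j+3)<\infty$. This includes long-range dependent processes, whose covariances are not summable.
\end{example}

All these results come from correlating the innovations $\xi_n$ with the reflection coefficients $f_n$ of the potential to the right of $n$. The sum $\sum\xi_nf_n$ is analytic in the energy, and $\sum\xi_nV_n\approx\sum\sigma_n^2$ appears as one of its Taylor coefficients. By Jensen's inequality, the sum cannot be small on a large set of real energies. At a real energy, an entropy inequality shows that it can be large only if the transfer matrix is large. Bounding the growth of matrix products from below by an entropy goes back to Furstenberg \cite{F} and Ledrappier \cite{L}; the version used here is pathwise and holds in finite volume. Section \ref{sec2} proves this inequality together with Theorems \ref{thm.szego}--\ref{thm.pp}. In Section \ref{sec3}, we replace $\xi_n$ by martingale differences for which the inequality is asymptotically an equality, and deduce Theorem \ref{thm.crit}.

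\section{Spectral analysis under a prediction hypothesis}\label{sec2}

\subsection{An entropy inequality in the disk}
For a bounded random variable $Z$ we write
\[
[Z]_n:=\tfrac13Z+\tfrac23\bbE_{n-1}Z .
\]
The next lemma combines an exponential supermartingale due to B.~Delyon \cite{De} with the Gibbs variational inequality.

\begin{lemma}\label{lem.ent}
For $M<n\le N$, let $\Gamma_n$ be an $\cF_{n-1}$-measurable automorphism of the unit disk $\bbD$, and let $e_n$ be bounded, complex-valued, and $\cF_n$-measurable, with $\bbE_{n-1}e_n=0$. There is a random variable $Y\ge0$ with $\bbE Y\le1$ such that, almost surely, for all $f\in\bbD$ and $f_n:=\Gamma_n(f)$,
\begin{equation}\label{ent}
\sum_n\Re(\bar e_nf_n)-\frac14\sum_n\Big([|e_n|^2]_n+\Re\big([\bar e_n^2]_nf_n^2\big)\Big)\le\log\frac1{1-|f|^2}+Y .
\end{equation}
The $n$th term of the second sum lies between $0$ and $2[|e_n|^2]_n$.
\end{lemma}

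\begin{proof}
The function $\log(1+x+x^2/3)-x+x^2/6$ vanishes at $0$ and has derivative $x^3/(9+9x+3x^2)$. Therefore $e^{x-x^2/6}\le1+x+x^2/3$ for all real $x$. For $\zeta\in\partial\bbD$, put $x_n(\zeta)=\Re(\bar e_n\Gamma_n(\zeta))$. Since $\bbE_{n-1}x_n=0$, we get $\bbE_{n-1}\exp(x_n-\frac12[x_n^2]_n)\le1$. Thus, with $d\zeta$ denoting normalized arc length,
\[
Z(\zeta):=\sum_n\big(x_n(\zeta)-\tfrac12[x_n(\zeta)^2]_n\big),\qquad Y:=\int_{\partial\bbD} e^{Z(\zeta)}\,d\zeta
\]
satisfy $\bbE Y\le1$. Because $2x_n^2=|e_n|^2+\Re(\bar e_n^2\Gamma_n(\zeta)^2)$, the left-hand side of \eqref{ent} is the harmonic extension of $Z$ evaluated at $f$. So it equals $\int ZP\,d\zeta$, where $P(\zeta)=(1-|f|^2)/|1-\bar f\zeta|^2$. By concavity of the logarithm,
\[
\int(Z-\log P)P\,d\zeta\le\log Y\le Y .
\]
Finally, $\int P\log P\,d\zeta=-\log(1-|f|^2)$, since $\log|1-\bar f\zeta|$ is harmonic in $\zeta$. The last assertion follows from $|f_n|\le1$.
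\end{proof}

\subsection{Reflection coefficients}
This subsection is deterministic. Fix $0\le M<N$ and $R\ge2$, let $E=\frac R2(z+z^{-1})$, and define rational functions of $z$ by
\begin{equation}\label{mf}
m_{N+1}:=z,\qquad m_n:=\frac1{E-V_n-m_{n+1}},\qquad f_n:=\frac{m_n-z}{1-zm_n},\qquad M<n\le N .
\end{equation}
They have real coefficients. If $|z|\le1$ and $\Im z>0$, then $\Im E\le0$, so all $m_n$ lie in the upper half-plane $\bbC_+$. Hence $f_n$ has no nonreal poles in $\overline\bbD$.

Now let $z=e^{\ii k}$ with $k\in(0,\pi)$. Then $w\mapsto(w-z)/(1-zw)$ maps $\bbC_+$ onto $\bbD$, and $m_n$ is the image of $m_{M+1}$ under the M\"obius action of $T_{M,n-1}(E)$. Consequently
\[
f_n=\Gamma_n(f_{M+1}),
\]
where the automorphism $\Gamma_n$ depends only on $k$, $R$, and $V_{M+1},\dots,V_{n-1}$. Under Hypothesis \ref{hyp}, Lemma \ref{lem.ent} therefore applies to the functions \eqref{mf}, and its right-hand side is $K+Y$, where
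\[
K=K(k):=-\log\big(1-|f_{M+1}(e^{\ii k})|^2\big).
\]
The formula for $Y$ shows that it is jointly measurable in $k$ and $\omega$ in all our applications.

\begin{lemma}\label{lem.refl}
(i) For $k\in(0,\pi)$,
\[
\big|K(k)-2\log\|T_{M,N}(R\cos k)\|\big|\le2\log(4/\sin k).
\]

(ii) If $R\ge2+\max_{M<n\le N}|V_n|$, then $|f_n|\le1$ on $\overline\bbD$, and
\[
f_n(z)=\Big(\frac2R-1\Big)z+\frac4{R^2}V_nz^2+O(z^3),\qquad z\to0 .
\]

(iii) If $R=2$, then
\[
\frac4\pi\int_0^\pi K(k)\sin^2k\,dk\le\sum_{M<n\le N}V_n^2 .
\]
\end{lemma}

\begin{proof}
(i) Let $\varrho$ be the hyperbolic distance in $\bbC_+$ and $T=T_{M,N}$. With $s=\varrho(T^{-1}z,z)$ we have $K=2\log\cosh(s/2)\in[s-\log4,s]$. Now use the triangle inequality, $\varrho(T^{-1}\ii,\ii)=2\log\|T\|$, and $\varrho(z,\ii)\le\log(2/\sin k)$.

(ii) For real $z$ with $0<|z|<1$ we have $|E-V_n|>2$, so $|m_n|<1$ by induction. Also $m_n=\frac2Rz+\frac4{R^2}V_nz^2+O(z^3)$, which gives the expansion. Thus $f_n$ has no poles in $\bbD$. It is bounded by $1$ on $\partial\bbD\setminus\{\pm1\}$, so it has no poles at $\pm1$ either, and the maximum principle applies.

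(iii) This bound is of the type used by Deift--Killip \cite{DK}. We may take $M=0$. Then $m_1$ is the Weyl function of the potential truncated at $N$. The $P_2$ sum rule of Killip--Simon \cite{KS}, with its nonnegative eigenvalue terms dropped, states that
\[
\frac4\pi\int_0^\pi\log\frac{\sin k}{\Im m_1(e^{\ii k})}\,\sin^2k\,dk\le\sum_{n\le N}V_n^2 .
\]
By \eqref{mf}, the logarithm equals $K+\log|1+zf_1|^2$. Inserting $j$ zeros in front of the potential replaces $f_1$ by $z^{2j}f_1$ and changes neither $K$ nor the right-hand side. It remains to note that
\[
\int_0^\pi\log|1+z^{2j+1}f_1|\sin^2k\,dk\to0,\qquad j\to\infty .
\]
On compact subsets of $(0,\pi)$ this follows from the power series of the logarithm and the Riemann--Lebesgue lemma. Near the endpoints, the integrand is dominated by $K+\log2$, which is integrable by (i).
\end{proof}

\subsection{Ergodic potentials via Jensen's inequality}

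\begin{proof}[Proof of Theorem \ref{thm.szego}]
We may assume $\sigma>0$. Let $\cF_n$ be generated by $(V_j)_{j\le n}$, take $M=0$, and define
\[
\Phi_N(z):=\frac1N\sum_{n=1}^N\bbE[\xi_nf_n(z)] .
\]
By Lemma \ref{lem.refl}(ii), these functions are analytic in $\bbD$, and continuous and uniformly bounded on $\overline\bbD$. Since $\bbE\xi_n=0$ and $\bbE\xi_nV_n=\sigma^2$, we have $\Phi_N(z)=4\sigma^2R^{-2}z^2+O(z^3)$. Jensen's inequality and the symmetry $\Phi_N(\bar z)=\overline{\Phi_N(z)}$ give
\begin{equation}\label{jen1}
\log\frac{16\sigma^4}{R^4}\le\frac1\pi\int_0^\pi\log|\Phi_N(e^{\ii k})|^2\,dk .
\end{equation}
For fixed $k$, apply Lemma \ref{lem.ent} with $e_n=\sigma^{-2}\Phi_N(e^{\ii k})\xi_n$ and take expectations. This yields
\begin{equation}\label{phiK}
\frac{|\Phi_N(e^{\ii k})|^2}{2\sigma^2}\le\frac{\bbE K(k)+1}N .
\end{equation}
By Lemma \ref{lem.refl}(i), $\limsup_N|\Phi_N(e^{\ii k})|^2\le4\sigma^2L(R\cos k)$. The integrands in \eqref{jen1} are uniformly bounded above, so Fatou's lemma gives \eqref{szego}.
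\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.krein}]
Let $\cF_n$ be generated by the integrals of $V$ over bounded intervals in $(-\infty,n]$. By stationarity, nondeterminism means that $\cF_1\ne\cF_0$ modulo null sets. For $\Im k\ge0$, $k\ne0$, let $u$ solve $-u''+V\chi_{[0,N]}u=k^2u$ with $u=e^{\ii kx}$ for $x\ge N$. Put
\[
m(x):=\frac{u'(x)}{u(x)},\qquad f_n(k):=\frac{m(n-1)-\ii k}{m(n-1)+\ii k}.
\]
For $k\in\bbC_+$, integration by parts gives
\[
\Im\big(\bar k\,u'(x)\overline{u(x)}\big)=\Im k\int_x^\infty\big(|u'|^2+(V\chi_{[0,N]}+|k|^2)|u|^2\big)>0,
\]
so $f_n$ maps $\bbC_+$ analytically into $\bbD$. For $k>0$ we again have $f_n=\Gamma_n(f_1)$ with $\cF_{n-1}$-measurable $\Gamma_n$. As in Lemma \ref{lem.refl}(i), $K=-\log(1-|f_1|^2)$ satisfies $\bbE K/N\to2L(k^2)$.

Next take $k=\ii\kappa$ with $\kappa\ge1$. The Riccati equation $m'=V\chi_{[0,N]}+\kappa^2-m^2$ shows that $-\sqrt{\kappa^2+A}\le m\le-\kappa$. It also shows that, for two potentials which agree on $[0,x]$, the values of $m(0)$, and hence those of $f_1$, differ by at most $Ce^{-2\kappa x}$. In particular, $g_\kappa:=\lim_Nf_1(\ii\kappa)$ exists, is real, and obeys $|g_\kappa-\bbE_1g_\kappa|\le Ce^{-2\kappa}$.

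We claim that $\bbE_1g_\kappa\ne\bbE_0g_\kappa$ for some $\kappa$. Otherwise $|g_\kappa-\bbE_0g_\kappa|\le Ce^{-2\kappa}$ for all rational $\kappa\ge1$. Take two copies of $V$ which are conditionally independent given $\cF_0$. Almost surely, their Weyl functions at energy $-\kappa^2$ differ by $O(\kappa e^{-2\kappa})$. By Simon's local Borg--Marchenko theorem \cite{S99}, such a bound implies that the potentials agree a.e.\ on $[0,1]$. Hence $\cF_1=\cF_0$, a contradiction.

Fix such a $\kappa$. Let $\xi_1:=\bbE_1g_\kappa-\bbE_0g_\kappa$, let $\xi_n$ be its translate by $n-1$, and let $\sigma^2:=\bbE\xi_1^2>0$. The functions $\Phi_N(k)=N^{-1}\sum_{n\le N}\bbE[\xi_nf_n(k)]$ are uniformly bounded and analytic in $\bbC_+$, and $\Phi_N(\ii\kappa)\to\bbE[\xi_1g_\kappa]=\sigma^2$. As in \eqref{phiK}, $\limsup_N|\Phi_N(\pm k)|^2\le4\sigma^2L(k^2)$ for $k>0$. Jensen's inequality at $\ii\kappa$ and Fatou's lemma give
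\[
\log\sigma^4\le\frac2\pi\int_0^\infty\log\big(4\sigma^2L(k^2)\big)\frac{\kappa\,dk}{\kappa^2+k^2}.
\]
Since $L$ is bounded on $[0,\infty)$, this completes the proof.
\end{proof}

\subsection{Decaying eigensolutions and criteria for spectral types}
In the absence of stationarity, we will control the transfer matrices only along a sparse sequence of lengths. The following deterministic lemma shows that this suffices. It rests on weak type bounds for Green's functions, a familiar tool in localization theory, cf.\ \cite{AM}.

\begin{lemma}\label{lem.sol}
Let $V$ be bounded and let $(N_j)$ be a nondecreasing, unbounded sequence of positive integers. For large $i$, let $n_i$ be the largest $N_j$ smaller than $2^i$. Then, for almost every $E$, equation \eqref{eig} has a nonzero solution $u$ such that
\begin{equation}\label{sol}
\sum_{2^i\le n<2^{i+1}}|u(n)|^2\le C(E)\,i^8\,2^i\,\|T_{n_i}(E)\|^{-2}\qquad\text{for all large }i .
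\end{equation}
\end{lemma}

\begin{proof}
For $\beta\in\{0,1\}$ and almost every $E$, all the boundary values $G^\beta(m,n)=\langle\delta_m,(H^\beta-E-\ii0)^{-1}\delta_n\rangle$ exist and are finite. Kolmogorov's weak type inequality for Stieltjes transforms implies that, for bounded intervals $I$ and $\psi\in\ell^2(\bbN)$,
\[
\int_I\big|\langle\delta_m,(H^\beta-E-\ii0)^{-1}\psi\rangle\big|^{1/2}dE\le C_I\|\psi\|^{1/2}.
\]
Take $\psi=\sum_{2^i\le n<2^{i+1}}\pm\delta_n$ and average over the signs. By Khintchine's inequality,
\[
\int_I\Big(2^{-i}\sum_{2^i\le n<2^{i+1}}|G^\beta(m,n)|^2\Big)^{1/4}dE\le C_I
\]
uniformly in $m$ and $i$. Multiplying by $i^{-2}$ and summing over $i$, we find that for almost every $E$,
\begin{equation}\label{green}
\sum_{2^i\le n<2^{i+1}}|G^\beta(m,n)|^2\le C(E)\,i^82^i,\qquad m\in\{n_i,n_i+1\},\quad\beta\in\{0,1\}.
\end{equation}

Define $u(0)=-1$ and $u(n)=G^0(1,n)$ for $n\ge1$. This is a solution of \eqref{eig}, and the resolvent identity gives $u(n)=(1+G^0(1,1))G^1(1,n)$ for $n\geq1$. Let $\varphi^\beta$ be the solution with $\varphi^\beta(1)=1$, $\varphi^\beta(0)=\beta$. Then $G^\beta(m,n)=\varphi^\beta(m)G^\beta(1,n)$ for $m\le n$. Since
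\[
\|T_m\|\le C\sum_{\beta=0,1}\big(|\varphi^\beta(m)|+|\varphi^\beta(m+1)|\big),
\]
the bound \eqref{sol} follows from \eqref{green}.
\end{proof}

We also collect the standard criteria that we need.

\begin{lemma}\label{lem.type}
Let $V$ be bounded and let $\cA\subset\bbR$ be a Borel set.

(i) Suppose that \eqref{eig} has a nonzero $\ell^2$ solution for each $E$ in a Borel set $\cA_0\subset\cA$ with $|\cA\setminus\cA_0|=0$. Then, for almost every $\beta$, the measure $\mu^\beta|_\cA$ is pure point and is carried by $\cA_0$.

(ii) Suppose that, for a fixed sequence $(N_j)$ and almost every $E\in\cA$, one has $\|T_{N_j}(E)\|\to\infty$ and $\sum_n\|T_n(E)\|^{-2}=\infty$. Then $\mu^\beta|_\cA$ is singular continuous for almost every $\beta$.
\end{lemma}

\begin{proof}
The average $\int\mu^\beta\,d\beta$ is Lebesgue measure \cite{SW}. Hence any given null set is $\mu^\beta$-null for almost every $\beta$.

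(i) An $\ell^2$ solution is subordinate. By subordinacy theory \cite{KP}, $\mu^\beta|_{\cA_0}$ is carried by the energies at which this solution obeys the boundary condition. These are eigenvalues.

(ii) By Last--Simon \cite{LS}, the absolutely continuous part of $\mu^\beta$ is carried by the set where $\liminf_j\|T_{N_j}\|<\infty$. As observed by Simon--Stolz \cite{SSt}, the inequality $\|T_nv\|\ge\|v\|/\|T_n\|$ excludes $\ell^2$ solutions wherever $\sum_n\|T_n\|^{-2}=\infty$.
\end{proof}

\subsection{Pure point spectrum without stationarity}
Let $\cI=[-2-A,2+A]$ if $\alpha=0$, and $\cI=[-2,2]$ if $\alpha>0$.

\begin{proposition}\label{prop.growth}
Assume the hypotheses of Theorem \ref{thm.pp} and let $N_j=\lfloor e^{j^3}\rfloor$. Almost surely, for almost every $E\in\cI$ and all sufficiently large $j$,
\[
\log\|T_{N_j}(E)\|\ge\tfrac14e^{-2j^2}N_j^{1-2\alpha}.
\]
\end{proposition}

\begin{proof}
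We use \eqref{mf} with the parameters
\[
N=N_j,\qquad t=j^2,\qquad B=N^{1-2\alpha},\qquad M=\lfloor B^{1/2}\rfloor,\qquad R=2+AM^{-\alpha}.
\]
Sums run over $M<n\le N$, and $j$ is so large that $e^{2t}\le B^{1/4}$. Constants may depend on the realization, but not on $j$ or $k$.

\emph{Step 1: probabilistic estimates.} For each $k$, apply Lemma \ref{lem.ent} to the eight sequences $e_n=s\,\ii^l\xi_n$ with $s\in\{1,e^{-t}\}$ and $l\in\{0,1,2,3\}$. Let $Y(k)$ be the sum of the eight error terms. The variables $\xi_n$ and $\xi_nV_n-\sigma_n^2$ are martingale differences bounded by $Cn^{-\alpha}$, so their sums have variance at most $CB$. By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely for all large $j$,
\begin{equation}\label{good}
\Big|\sum\xi_n\Big|\le B^{3/4},\qquad\Big|\sum(\xi_nV_n-\sigma_n^2)\Big|\le B^{3/4},\qquad\int_0^\pi Y(k)\,dk\le B^{1/4}.
\end{equation}
Fix a realization for which \eqref{unpred} and \eqref{good} hold. Since $\sum_{n\le M}\sigma_n^2\le CB^{1/2}$, we have $\sum\xi_nV_n\ge cB$ for large $j$, with $c>0$. By Lemma \ref{lem.refl}(ii),
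\[
F(z):=\sum\xi_n\big(f_n(z)+(1-2/R)z\big)=\frac{4z^2}{R^2}\sum\xi_nV_n+O(z^3)
\]
is analytic on $\overline\bbD$. Jensen's inequality gives
\begin{equation}\label{jen2}
\int_0^\pi\log\frac{|F(e^{\ii k})|}B\,dk\ge-C .
\end{equation}
On the other hand, $\sum[\xi_n^2]_n\le CB$ and $B^{3/4}\le e^{-t}B$. Thus \eqref{ent} and \eqref{good} imply
\begin{equation}\label{Fbound}
|F(e^{\ii k})|\le C\Big(sB+\frac{K(k)+Y(k)}s\Big),\qquad s\in\{1,e^{-t}\}.
\end{equation}

\emph{Step 2: an upper bound.} We show that
\begin{equation}\label{logplus}
\int_0^\pi\log^+\frac{|F(e^{\ii k})|}B\,dk\le C .
\end{equation}
Write $\Lambda(E)=\log\|T_{M,N}(E)\|$. By \eqref{Fbound} with $s=1$, \eqref{good}, and Lemma \ref{lem.refl}(i), it suffices to bound
\[
\int_{-R}^R\log\Big(1+\frac{\Lambda(E)}B\Big)\frac{dE}{\sqrt{R^2-E^2}} .
\]
We always have $\Lambda\le CN$ on $[-R,R]$, which settles the case $\alpha=0$. If $\alpha>0$, the region $2<|E|<R$ contributes at most $CM^{-\alpha/2}\log N\le C$. The interval $[-2,2]$ contributes at most
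\[
\int_0^\pi\log\Big(1+\frac{\Lambda(2\cos k)}B\Big)dk\le\int_0^\pi\Big(\frac{\Lambda(2\cos k)\sin^2k}B-\log\sin^2k\Big)dk .
\]
This is bounded by Lemma \ref{lem.refl}(i), (iii), used with $R=2$, because $\sum V_n^2\le CB$.

\emph{Step 3: the exceptional energies.} Let $\cB$ be the set of $k$ for which $K(k)\le e^{-2t}B$ and $Y(k)\le B^{1/2}$. By \eqref{Fbound} with $s=e^{-t}$, we have $|F|\le Ce^{-t}B$ on $\cB$. Comparing with \eqref{jen2} and \eqref{logplus} gives $|\cB|\le C/t$. By \eqref{good}, $|\{Y>B^{1/2}\}|\le B^{-1/4}$. Hence, outside a set of measure $C/t$, we have $K>e^{-2t}B\ge B^{3/4}$ and $\sin k\ge1/t$. For such $k$ and large $j$,
\[
2\log\|T_N(R\cos k)\|\ge K-2\log(4t)-CM\ge\tfrac12e^{-2t}B .
\]
The maps $k\mapsto R\cos k$ are uniformly Lipschitz and their ranges contain $\cI$. So the asserted bound fails on a subset of $\cI$ of measure at most $Cj^{-2}$, and the Borel--Cantelli lemma concludes the proof.
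\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.pp}]
Apply Lemma \ref{lem.sol} to the sequence of Proposition \ref{prop.growth}. Since $\log N_{j+1}/\log N_j\to1$, we have $n_i=2^{i(1-o(1))}$. Therefore $\log\|T_{n_i}(E)\|\ge2^{i(1-2\alpha-o(1))}$ for almost every $E\in\cI$, and \eqref{sol} implies \eqref{decay}. The essential spectrum of $H^0$ is contained in $\cI$. Thus all but countably many $E\notin\cI$ lie in its resolvent set, where the Weyl solution decays exponentially by the Combes--Thomas estimate. This proves (a). Part (b) follows from Lemma \ref{lem.type}(i), since an $\ell^2$ solution is unique up to a constant factor.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\cF_n$ be generated by $(X_j)_{j\le n}$. Then $n^{2\alpha}\sigma_n^2=\bbE_{n-1}(X_n-\bbE_{n-1}X_n)^2$ is a stationary ergodic sequence with positive mean. Birkhoff's theorem and summation by parts give \eqref{unpred}.
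\end{proof}

\section{Critically decaying potentials. The spectral transition}\label{sec3}

This section is devoted to Theorem \ref{thm.crit}, whose hypotheses are assumed throughout. We realize $X$ on the sequence space $\Omega=[-A,A]^\bbZ$ with the shift $\tau$, so that $X_n=X_0\circ\tau^n$. We use \eqref{mf} with $M=0$ and $R=2$, write $K_N$ for $K$, and denote
\[
b(z):=\frac{z^2}{1-z^2},\qquad\langle Z\rangle:=\frac4\pi\,\bbE\int_0^\pi Z(k)\sin^2k\,dk .
\]
For $z=e^{\ii k}$,
\begin{equation}\label{bid}
4\sin^2k\;\bar b=1/b,\qquad4\sin^2k\;\bar b^2=-z^{-2}.
\end{equation}

\subsection{Martingale decomposition of the potential}
We use the frequency-dependent martingale differences that appear in the work of Peligrad--Wu \cite{PW} on Fourier transforms of stationary processes. Let $\Delta=\bbE_0-\bbE_{-1}$. By regularity, $X_0$ is the orthogonal sum of the variables $(\Delta X_j)\circ\tau^{-j}$, $j\ge0$. Therefore
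\[
d(w):=\sum_{j\ge0}w^j\Delta X_j
\]
converges in $L^2(\partial\bbD\times\Omega)$, whose norm and inner product we denote by $\|\cdot\|$ and $(\cdot,\cdot)$. Comparing Fourier coefficients shows that
\[
\bbE|d(e^{\ii\theta})|^2=S(\theta),\qquad\|d\|^2=\bbE X_0^2 .
\]
Since $d$ is a nonzero vector-valued $H^2$ function, $S>0$ almost everywhere.

We approximate $d$ by polynomials that vanish at $w=1$; this will suppress the contribution of the band edges. Set
\[
P_\ell(w):=\sum_{0\le j<\ell}w^j\Delta X_j,\qquad d^{(\ell)}(w):=P_\ell(w)-\frac{P_\ell(1)}{\ell^2}\sum_{0\le j<\ell^2}w^j .
\]
Write $\|p\|_1$ for the sum of the moduli of the coefficients of a polynomial $p$. We have $\|d-P_\ell\|=r_\ell$ and $\bbE P_\ell(1)^2\le\ell\|d\|^2$. Hence
\begin{equation}\label{dl}
d^{(\ell)}(1)=0,\qquad\deg d^{(\ell)}<\ell^2,\qquad\|d^{(\ell)}\|_1\le4A\ell,\qquad\|d-d^{(\ell)}\|^2\le2r_\ell^2+C/\ell .
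\end{equation}
Fix an infinite set $\cL\subset\bbN$, containing $1$, such that
\begin{equation}\label{Lsum}
\sum_{\ell\in\cL}\|d-d^{(\ell)}\|^2<\infty .
\end{equation}
If \eqref{loglog} holds, we take $\cL=\{1\}\cup\{2^{2^i}:i\ge0\}$, which obeys \eqref{Lsum} because $r_n$ is nonincreasing. Let $\ell_n$ be the largest element of $\cL$ not exceeding $n^{1/20}$. For $z=e^{\ii k}$, define
\begin{gather*}
d_n:=d^{(\ell_n)}(z^2)\circ\tau^n,\qquad W_N:=\sum_{n\le N}\frac1{\sqrt n}\Re\big(\bar b\bar d_nf_n\big),\\
Q_N:=\sum_{n\le N}\frac1n\Big(|b|^2[|d_n|^2]_n+\Re\big(\bar b^2[\bar d_n^2]_nf_n^2\big)\Big)\ge0 .
\end{gather*}
For $s\in\bbR$, Lemma \ref{lem.ent} with $e_n=2sn^{-1/2}bd_n$ reads
\begin{equation}\label{var}
2sW_N-s^2Q_N\le K_N+Y_{N,s},\qquad Y_{N,s}\ge0,\quad\bbE Y_{N,s}\le1 .
\end{equation}
We will show that \eqref{var} is nearly an equality at $s=1$. This forces $W_N$, $Q_N$, and $K_N$ to have the same asymptotics.

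\subsection{Auxiliary estimates for reflection coefficients}
The first estimate is deterministic. We abbreviate $\oint g=\frac1{2\pi}\int_{-\pi}^\pi g(e^{\ii k})\,dk$.

\begin{lemma}\label{lem.contour}
Fix $n\le N$, put $V_j=0$ for $j>N$, and suppose that $|V_j|\le v$ for $j\ge n$. Let $p(w)=\sum_{j=0}^\nu p_jw^j$, where $\nu\ge2$ and $0<4\nu^4v\le1$. Then, with an absolute constant $C$,
\begin{equation}\label{c1}
\Big|\oint p(z^{-2})f_n^2\Big|\le C\|p\|_1v^{1/2}.
\end{equation}
If in addition $p(1)=0$, then
\begin{equation}\label{c2}
\Big|\oint p(z^{-2})\frac{f_n}b-\sum_jp_jV_{n+j}\Big|\le C\|p\|_1\nu v^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
In terms of $y_j:=V_j+m_{j+1}-z$ for $j\le N$ and $y_{N+1}:=0$, formulas \eqref{mf} become
\[
y_j=V_j+\frac{z^2y_{j+1}}{1-zy_{j+1}},\qquad f_n=\frac{z^2y_n}{1-z^2-zy_n},\qquad\frac{f_n}b=y_n+\frac{zy_n^2}{1-z^2-zy_n}.
\]
Let $2\sqrt v\le\eta\le1/2$ and $|z|\le1-\eta$. Downward induction gives $|y_j|\le v/\eta\le\eta/4$ for $j\ge n$. Consequently $|1-z^2-zy_n|\ge3\eta/4$ and $|y_j-V_j-z^2y_{j+1}|\le v^2/\eta^2$. It follows that
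\begin{equation}\label{inside}
|f_n|\le\frac{2v}{\eta^2},\qquad\Big|\frac{f_n}b-\sum_{j\ge0}z^{2j}V_{n+j}\Big|\le\frac{3v^2}{\eta^3}.
\end{equation}

Put $\eta_0=2\sqrt v\le\nu^{-2}$. The poles of $f_n$ in $\overline\bbD$ are real and different from $\pm1$. By \eqref{inside}, they lie in the two regions
\[
\Omega_\pm:=\{z:1-\eta_0<|z|<1,\ |\arg(\pm z)|<\eta_0\}.
\]
We claim that $|f_n|\le C$ on $\partial\Omega_\pm$. On the outer arcs $|f_n|\le1$, and on the inner arcs \eqref{inside} applies. On the radial sides we use
\[
f_n=-\frac1z+\frac{z^{-1}-z}{1-zm_n},\qquad|1-zm_n|\ge|\sin\arg z| ,
\]
where the inequality holds because $m_n$ and $z^{-1}$ lie in opposite half-planes.

By Cauchy's theorem, each of our integrals, taken against $dz/(2\pi\ii z)$, is the sum of the integrals over $\partial\Omega_\pm$ and over the circle $|z|=1-1/\nu$. On all these curves $|p(z^{-2})|\le C\|p\|_1$. The curves $\partial\Omega_\pm$ have length $O(\eta_0)$. On them, $|1/b|\le C\eta_0$, and $|p(z^{-2})|\le C\|p\|_1\nu\eta_0$ if $p(1)=0$. Their contributions are therefore bounded by the right-hand sides of \eqref{c1} and \eqref{c2}. On the circle, use \eqref{inside} with $\eta=1/\nu$. There $|f_n|^2\le4v^2\nu^4\le v$, which proves \eqref{c1}. The power series in \eqref{inside} contributes exactly $\sum_jp_jV_{n+j}$, and the remainder is at most $3v^2\nu^3\le2\nu v^{3/2}$. This proves \eqref{c2}.
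\end{proof}

\begin{lemma}\label{lem.defect}
With $\varepsilon_N:=\sum_{n\le N}n^{-1}\|d-d^{(\ell_n)}\|^2$, one has
\[
\langle K_N-2W_N+Q_N\rangle\le\varepsilon_N+C .
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem.contour} applies with $v=An^{-1/2}$ and $\nu=2\ell_n^2$ for all $n$ beyond some $n_0$. The terms with $n\le n_0$ contribute $O(1)$ to $\langle W_N\rangle$ and $\langle Q_N\rangle$.

Let $p=d^{(\ell_n)}\circ\tau^n$, a polynomial with real coefficients. By \eqref{bid}, \eqref{dl}, and \eqref{c2},
\[
\big\langle\Re(\bar b\bar d_nf_n)\big\rangle=\bbE\oint p(z^{-2})\frac{f_n}b=\sum_{j\le N-n}\bbE[p_jV_{n+j}]+O(n^{-3/5}).
\]
If $n\le N-\ell_N^2$, the sum includes all coefficients of $p$. Replacing $V_{n+j}$ by $n^{-1/2}X_{n+j}$ changes it by $O(\ell_n^3n^{-3/2})$. The resulting sum equals $n^{-1/2}(d^{(\ell_n)},d)$, because the coefficients of $d^{(\ell)}$ lie in the range of the orthogonal projection $\Delta$. The last $\ell_N^2$ values of $n$ contribute $O(\ell_N^3/N)$ to $\langle W_N\rangle$. Thus
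\[
\langle W_N\rangle=\sum_{n\le N}\frac1n(d^{(\ell_n)},d)+O(1).
\]
Next, \eqref{bid} and \eqref{c1}, applied to the polynomial $w[p(w)^2]_n$, give
\[
\big\langle\Re(\bar b^2[\bar d_n^2]_nf_n^2)\big\rangle=O(\ell_n^2n^{-1/4})=O(n^{-3/20}).
\]
Hence $\langle Q_N\rangle=\sum_{n\le N}n^{-1}\|d^{(\ell_n)}\|^2+O(1)$. Finally, $\langle K_N\rangle\le\sum_{n\le N}n^{-1}\|d\|^2$ by Lemma \ref{lem.refl}(iii). Combining the three estimates proves the lemma.
\end{proof}

\begin{lemma}\label{lem.Q}
For almost every $k$, almost surely, $Q_N/\log N\to2\gamma(2\cos k)$.
\end{lemma}

\begin{proof}
We use Birkhoff's theorem in its logarithmic form: for $Z\in L^1(\Omega)$,
\begin{equation}\label{birk}
\frac1{\log N}\sum_{n\le N}\frac{Z\circ\tau^n}n\to\bbE Z\qquad\text{almost surely.}
\end{equation}
Fix $z=e^{\ii k}$ such that $\bbE|d(z^2)|^2=S(2k)<\infty$, such that $\sum_{\ell\in\cL}\bbE|d^{(\ell)}(z^2)-d(z^2)|^2<\infty$, and such that $z^4$ is not an eigenvalue of $Z\mapsto Z\circ\tau$ on $L^2(\Omega)$. By \eqref{Lsum} and the separability of $L^2(\Omega)$, this excludes a null set of $k$.

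Put $\tilde d_n=d(z^2)\circ\tau^n$. For each $\ell_*$ and all large $n$,
\[
|d_n-\tilde d_n|^2\le\sum_{\ell\in\cL,\ \ell\ge\ell_*}|d^{(\ell)}(z^2)-d(z^2)|^2\circ\tau^n .
\]
Applying \eqref{birk} and letting $\ell_*\to\infty$, we get $\sum_{n\le N}n^{-1}[|d_n-\tilde d_n|^2]_n=o(\log N)$. By the Cauchy--Schwarz inequality, replacing $d_n$ by $\tilde d_n$ changes $Q_N$ by $o(\log N)$. By \eqref{birk}, the first part of $Q_N$ is then $(|b|^2S(2k)+o(1))\log N$, and $|b|^2S(2k)=2\gamma$.

It remains to show that $\sum_{n\le N}n^{-1}\chi_nf_n^2=o(\log N)$ for the stationary integrable sequence $\chi_n:=\overline{[\tilde d_n^2]_n}$. The automorphism taking $f_n$ to $f_{n+1}$ depends smoothly on $V_n$, and it is multiplication by $z^{-2}$ when $V_n=0$. Hence $f_{n+j}^2=z^{-4j}f_n^2+O(jn^{-1/2})$, uniformly in $N\ge n+j$. Almost surely, $\chi_n/n\to0$ and $\sum_n|\chi_n|n^{-3/2}<\infty$. Averaging over $J$ shifts of the summation index, we obtain for fixed $J$
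\[
\sum_{n\le N}\frac{\chi_nf_n^2}n=\sum_{n\le N-J}\frac{f_n^2}n\cdot\frac1J\sum_{0\le j<J}z^{-4j}\chi_{n+j}+O(1).
\]
By \eqref{birk}, the modulus of this expression is at most
\[
\Big(\bbE\Big|\frac1J\sum_{0\le j<J}z^{-4j}\chi_j\Big|+o(1)\Big)\log N .
\]
Since $z^4$ is not an eigenvalue, the expectation tends to $0$ as $J\to\infty$, by the mean ergodic theorem and the density of $L^2$ in $L^1$.
\end{proof}

\subsection{Growth of the transfer matrices}

\begin{proposition}\label{prop.crit}
One has $\log\|T_N\|/\log N\to\gamma$ in measure on $\Omega\times(-2,2)$. If \eqref{loglog} holds, then for every $q>1$ the convergence holds almost everywhere along $N_j=\lfloor\exp(q^j)\rfloor$.
\end{proposition}

\begin{proof}
Fix $\eta\in(0,1]$ and set
\[
Y_N:=Y_{N,1}+Y_{N,1+\eta}+Y_{N,1-\eta},\qquad D_N:=K_N-2W_N+Q_N+Y_N .
\]
By \eqref{var} with $s=1$, we have $D_N\ge0$. By Lemma \ref{lem.defect},
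\begin{equation}\label{DY}
\langle D_N+Y_N\rangle\le\varepsilon_N+C .
\end{equation}
Inequality \eqref{var} with $s=1\pm\eta$ gives $2\eta|W_N-Q_N|\le\eta^2Q_N+D_N$. Since $K_N-Q_N=D_N-Y_N+2(W_N-Q_N)$, we conclude that
\begin{equation}\label{KQ}
|K_N-Q_N|\le\eta Q_N+\frac2\eta(D_N+Y_N).
\end{equation}
Now $\varepsilon_N=o(\log N)$, so $(D_N+Y_N)/\log N\to0$ in measure. As $\eta$ is arbitrary, \eqref{KQ} and Lemma \ref{lem.Q} show that $K_N/\log N\to2\gamma$ in measure. The first assertion follows from Lemma \ref{lem.refl}(i).

Assume \eqref{loglog}. For $\ell\in\cL\setminus\{1\}$, we have $\ell_n=\ell$ exactly when $\ell^{20}\le n<\ell^{40}$. Therefore
\[
\sum_j\frac{\varepsilon_{N_j}}{\log N_j}\le C_q\sum_n\frac{\|d-d^{(\ell_n)}\|^2}{n\log(n+1)}\le C_q'\sum_{\ell\in\cL}\|d-d^{(\ell)}\|^2<\infty .
\]
Also $\sum_j1/\log N_j<\infty$. By \eqref{DY}, $(D_{N_j}+Y_{N_j})/\log N_j\to0$ almost everywhere. Using \eqref{KQ} for a sequence $\eta\downarrow0$ gives the second assertion.
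\end{proof}

\subsection{Singular continuous and pure point spectrum}

\begin{proof}[Proof of Theorem \ref{thm.crit}]
The statement about transfer matrices is contained in Proposition \ref{prop.crit}.

(a) Along a subsequence, the convergence holds almost everywhere. Since $\gamma>0$ almost everywhere, $\|T_N\|\to\infty$ almost everywhere along this subsequence. Convergence in measure also implies that
\[
\frac1N\sum_{N<n\le2N}\min\Big\{1,\Big|\frac{\log\|T_n\|}{\log n}-\gamma\Big|\Big\}\to0
\]
in $L^1(\Omega\times(-2,2))$, and hence almost everywhere along a subsequence. Consider a point where this holds and $\gamma<1/2$. For infinitely many $N$, at least half of the integers $n\in(N,2N]$ satisfy $\|T_n\|^2\le n$. Thus $\sum_n\|T_n\|^{-2}=\infty$. The claim follows from Fubini's theorem and Lemma \ref{lem.type}(ii).

(b) For rational $q>1$, apply Lemma \ref{lem.sol} with $N_j=\lfloor\exp(q^j)\rfloor$. Then $n_i\ge2^{i(1/q-o(1))}$. By Proposition \ref{prop.crit}, almost surely and for almost every $E\in(-2,2)$, there is a nonzero solution with
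\[
\sum_{2^i\le n<2^{i+1}}|u(n)|^2\le2^{i(1-2\gamma(E)/q+o(1))}.
\]
It lies in $\ell^2$ if $2\gamma(E)>q$. Letting $q\downarrow1$, we obtain an $\ell^2$ solution at almost every $E$ with $\gamma(E)>1/2$, and Lemma \ref{lem.type}(i) completes the proof.
\end{proof}

\end{document}
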